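\documentclass{amsart}
\usepackage{amssymb}

\title{Inhomogeneous Strichartz estimates for large time exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\qt}{{\widetilde q}}
\newcommand{\rt}{{\widetilde r}}
\newcommand{\lt}{{\widetilde\lambda}}
\newcommand{\Vt}{{\widetilde V}}
\newcommand{\gt}{{\widetilde\gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
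\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle

\section{Introduction}

Let $n\ge3$ and let $U(t)=e^{it\Delta}$ be the Schr\"odinger group on
$\R^n$. It is unitary on $L^2$ and maps $L^1$ to $L^\infty$ with norm
$O(|t|^{-n/2})$. We write
\[
  TT^*F(t)=\int U(t-s)F(s)\,ds,\qquad
  (TT^*)_RF(t)=\int_{s<t}U(t-s)F(s)\,ds .
\]
Up to a constant factor, the second expression solves the Schr\"odinger
equation with forcing term $F$. We study the estimate
\begin{equation}\label{eq:global}
  \|(TT^*)_RF\|_{L^q_t(\R;L^r_x)}\les\|F\|_{L^{\qt'}_t(\R;L^{\rt'}_x)},
\end{equation}
where $1\le q,\qt<\infty$ and $1\le r,\rt\le\infty$.

\begin{definition}
A pair $(q,r)$ is \emph{acceptable} if $1/q<n(1/2-1/r)$. The four
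exponents are in the \emph{non sharp case} if
\begin{equation}\label{eq:scaling}
  \frac1q+\frac1\qt=\frac n2\Bigl(1-\frac1r-\frac1\rt\Bigr)<1 .
\end{equation}
We also set
\[
  \gamma=\frac{n-2}r-\frac n\rt,\qquad \gt=\frac{n-2}\rt-\frac nr .
\]
\end{definition}

Scaling and translation invariance show that \eqref{eq:global} requires
\eqref{eq:scaling} with $\le$ in place of $<$. Extending work of
Kato~\cite{Kato} and of Keel and Tao~\cite{KT}, Foschi and Vilela found
independently a large set of valid exponents. We quote the result in
the form given in~\cite{F}.

\begin{theorem}[\cite{F,V}]\label{thm:FV}
In the non sharp case, \eqref{eq:global} holds if both pairs are
acceptable and $\gamma,\gt\le0$. If \eqref{eq:global} holds, then both
pairs are acceptable, $\gamma\le2/q$ and $\gt\le2/\qt$.
\end{theorem}

What happens for $0<\gamma\le2/q$ is asked in \cite[Section~7]{F}.
Taggart~\cite{Tag} extended the positive result to other scales of
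spaces. Koh~\cite{Koh} and Koh and Seo~\cite{KS} treated corner points
at which $\gamma=0$. Bez, Cunanan and Lee~\cite{BCL}, who record the
problem as open, proved weak type bounds where acceptability just
fails. As far as we know, no published result gives \eqref{eq:global}
for any exponents with $\gamma>0$.

We close the gap when $q$ is large, and we also decide the boundary case
$\gamma=2/q$.

\begin{theorem}[Global estimates]\label{thm:global}
For every $n\ge3$ there is $c_n>0$ with the following property. Assume
\eqref{eq:scaling} and
\begin{equation}\label{eq:wedge}
  \frac1q\le c_n\Bigl(\frac12-\frac1r\Bigr).
\end{equation}
Then \eqref{eq:global} holds if and only if $(\qt,\rt)$ is acceptable and
\[
  \frac{n-2}r-\frac2q<\frac n\rt .
\]
\end{theorem}

\begin{remark}
For each $2<r<2(n-1)/(n-2)$ and all large $q$, every value
$\gamma\in(0,2/q)$ occurs in the theorem. The new exponents therefore
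fill an open part of the scaling hyperplane. By duality, the theorem
also holds with the two pairs exchanged.
\end{remark}

\begin{remark}
The energy and dispersive estimates alone cannot give this result. Both
are satisfied by the non-elliptic Schr\"odinger groups, and for these
groups the sufficient conditions of theorem~\ref{thm:FV} are also
necessary (example~\ref{ex:cone}). This answers the last question of
\cite{F} in the non sharp case, for the decay rate $n/2$.
\end{remark}

\begin{remark}
We do not determine the range of \eqref{eq:global} outside
\eqref{eq:wedge}, and the constant $c_n$ produced by the proof is
effective but very small. A hypothesis of this form is unavoidable: a
new necessary condition (example~\ref{ex:track}) shows that the theorem
is false with any $c_n>1/2$.
\end{remark}

The global result is deduced from a local one. Let $I=[0,1]$ and let $J$
be a unit interval to the right of $I$, with $\dist(I,J)\approx1$.

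\begin{theorem}[Local estimates]\label{thm:local}
There is $\kappa=\kappa(n)\in(0,1/2]$ such that
\begin{equation}\label{eq:local}
  \|TT^*F\|_{L^q_t(J;L^r_x)}\les\|F\|_{L^{\qt'}_t(I;L^{\rt'}_x)}
\end{equation}
whenever $1<q,\qt,r,\rt<\infty$ and
\begin{equation}\label{eq:localrange}
  0<\gamma<\frac2q,\qquad
  \frac1q<\kappa\min\Bigl\{\frac1r,\ 1-\frac2r,\ \frac1\qt-\frac1r\Bigr\}.
\end{equation}
\end{theorem}

The condition $\gamma\le2/q$ comes from a source of width $1/N$ whose
solution has size one on a set of measure $N^{n-2}$, during a time
$N^{-2}$. The core of the paper is that no source can focus in this way
for much longer, even if the times are scattered arbitrarily.

\begin{theorem}[Focusing times]\label{thm:focus}
Let $N\ge1$ and $0<\eps<1$. Let $F$ have compact support in
$I\times\R^n$, with $\|F(s)\|_{L^1}\le1$ and $\|F(s)\|_{L^\infty}\le N^n$
for all $s$. Then the set of $t\in J$ for which
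\[
  \bigl|\{x:|TT^*F(t,x)|>\eps\}\bigr|>\eps N^{n-2}
\]
has measure at most $C\eps^{-C}N^{-2}$, where $C=C(n)$.
\end{theorem}

The proof uses the sum-product phenomenon. The solution is a
superposition of quadratic phases indexed by points of
$\R\times\R^n$, and time acts on these points by a projective map.
Focusing at two times makes the set of points structured both for
addition and for the second derivative of this map, which is the
multiplication of dual numbers. Only straight lines carry both
structures. For points on a line, the positivity of $|x|^2$ produces
decay.

Constants depend only on $n$ and on the exponents. When a parameter
$M\ge2$ is present, $X\lea Y$ means $X\le CM^CY$ with $C=C(n)$.

\section{Proof of the local estimates}

\begin{proof}[Proof of theorem~\ref{thm:local}, assuming theorem~\ref{thm:focus}]
Let $\mB(F,G)=\int_J\int TT^*F\,\overline G\,dx\,dt$. It is enough to
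bound this form on compactly supported functions. Call $G$ a
\emph{block of size $(\lambda,V)$}, with $0<\lambda\le1$ and $V>0$, if
$G(t)=0$ outside a set of times of measure at most $\lambda$, and each
$G(t)$ is bounded by $1/V$ and supported on a set of measure at most $V$.

Let $F$ and $G$ be blocks of sizes $(\lt,\Vt)$ and $(\lambda,V)$. Define
$N,\Lambda,b$ by
\[
  \Vt=N^{-n},\qquad V=\Lambda N^{n-2},\qquad |\mB(F,G)|=\lambda\lt\,b .
\]
We claim that \eqref{eq:localrange} implies
\begin{equation}\label{eq:block}
  b\les\lt^{-1/\qt}\Vt^{-1/\rt}\lambda^{-1/q}V^{-1/r}
  =\lt^{-1/\qt}\lambda^{-1/q}\Lambda^{-1/r}N^{-\gamma}.
\end{equation}
The dispersive estimate gives $|TT^*F|\les\lt$ on $J$, so $b\les1$. The
endpoint Strichartz estimate~\cite{KT} gives
\begin{equation}\label{eq:energy}
  \|TT^*F(t)\|_{L^2}\les\|F\|_{L^2_tL^{2n/(n+2)}_x}
  \le\lt^{1/2}N^{(n-2)/2},
\end{equation}
so $b\les(\lt\Lambda)^{-1/2}$. Hence
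\begin{equation}\label{eq:old}
  b\les(\lt\Lambda)^{-a},\qquad 0\le a\le1/2 .
\end{equation}
If $N\le1$, the choice $a=1/r$ proves \eqref{eq:block}.

Let $N\ge1$. Separating the times described in theorem~\ref{thm:focus}
from the others, we get
$|\mB(F,G)|\les\lambda\eps(1+\Lambda^{-1})+\eps^{-C}N^{-2}$, where we may
assume $C\ge1$. Put $\kappa=1/(C+1)$. If $N^2\lambda>1$ we take
$\eps=(N^2\lambda)^{-\kappa}$, and otherwise we use $b\les1$. In both
cases
\begin{equation}\label{eq:new}
  b\les\lt^{-1}(1+\Lambda^{-1})(N^2\lambda)^{-\kappa}.
\end{equation}
Take the geometric mean of \eqref{eq:new} and \eqref{eq:old} with weights
$\theta=1/(\kappa q)$ and $1-\theta$. If $\Lambda\le1$ choose $a=0$ and
use $\theta<1/r$. If $\Lambda>1$ choose $a=1/(r(1-\theta))$, which is
allowed because $\theta<1-2/r$. We obtain
\[
  b\les\lt^{-\theta-1/r}\Lambda^{-1/r}(N^2\lambda)^{-1/q}.
\]
Since $\theta+1/r<1/\qt$ and $\gamma<2/q$, this proves \eqref{eq:block}.

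Now let $\|G\|_{L^{q'}L^{r'}}=1$. Cut $t\mapsto\|G(t)\|_{L^{r'}}$, and then
each $G(t)$, at the values which their decreasing rearrangements take at
dyadic points. This gives
$G=C\sum\lambda^{-1/q'}V^{1/r}G_{\lambda,V}$, where the $G_{\lambda,V}$
are blocks and $\lambda\le1$, $V$ are dyadic. Decompose $F$ in the same
way. The conditions \eqref{eq:localrange} are open, so we may apply
\eqref{eq:block} with nearby exponents $q_1,r_1,\qt_1,\rt_1$. The
corresponding term of $\mB(F,G)$ is at most a constant times
\[
  \lambda^{1/q-1/q_1}\,V^{1/r-1/r_1}\,
  \lt^{1/\qt-1/\qt_1}\,\Vt^{1/\rt-1/\rt_1}.
\]
For each term we give the four powers a fixed small modulus, with signs
that make each factor at most one. The resulting series converges.
\end{proof}

\section{Proof of the global estimates}

We use the following result of \cite[Sections~2--4]{F}, which is proved
there by rescaling and a Whitney decomposition of $\{s<t\}$. Assume
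\eqref{eq:scaling}. If \eqref{eq:local} holds, with the given $r,\rt$, for
all time exponents in a neighborhood of $(q,\qt)$, then
\eqref{eq:global} holds.

\begin{proof}[Proof of theorem~\ref{thm:global}]
Take $c_n=\kappa/2$ and write $\beta=1/2-1/r$. By \eqref{eq:wedge}, we
have $\beta>0$ and $1/q\le1/8$, and $(q,r)$ is acceptable. Condition
\eqref{eq:scaling} reads
\begin{equation}\label{eq:scaling2}
  \frac1q+\frac1\qt=\frac12+(n-1)\beta+\frac\gamma2<1 .
\end{equation}

Suppose that $0<\gamma<2/q$. Then \eqref{eq:scaling2} gives $\beta<1/4$
and $1/\qt>1/2$, so the minimum in \eqref{eq:localrange} exceeds $\beta$.
Also $\rt>r$, and $\rt<\infty$ because $n/\rt>1/4-2/q\ge0$.
Theorem~\ref{thm:local} therefore applies in a neighborhood of $(q,\qt)$,
and \eqref{eq:global} follows.

Suppose that $\gamma\le0$ and $(\qt,\rt)$ is acceptable. By
theorem~\ref{thm:FV} it is enough to check that $\gt\le0$, which is clear
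if $r\le\rt$. Under \eqref{eq:scaling}, acceptability of $(\qt,\rt)$ means
$n(1/\rt-1/r)<2/q$, that is, $\gt<2/q-2/\rt$. If $r>\rt$, then
$2/\rt>1/r+1/\rt>1-2/n>2/q$, so $\gt<0$.

Conversely, acceptability is necessary by theorem~\ref{thm:FV}, and the
strict inequality $\gamma<2/q$ is necessary by example~\ref{ex:focus}.
\end{proof}

\section{Superpositions of chirps}

We turn to theorem~\ref{thm:focus}. Put $K=N^2$ and $\delta=1/K$. After
the change of variable $x\mapsto2Nx$ the propagator is
$S(\tau)=e^{i\tau\Delta/4K}$. For $p=(u,w)\in\R\times\R^n$ define the
\emph{chirp}
\[
  e_p(x)=e^{iK(u|x|^2-2w\cdot x)},\qquad\text{so that}\quad
  e_pe_{p'}=e_{p+p'} .
\]
If $\sigma=1+\tau u>0$, a Gaussian integral gives
$S(\tau)e_p=\sigma^{-n/2}e^{i\phi(p,\cdot)}$, where
\begin{equation}\label{eq:phi}
  \phi(p,x)=K\,\frac{u|x|^2-2w\cdot x-\tau|w|^2}\sigma
  =\frac K\tau\Bigl(|x|^2-\frac{|x+\tau w|^2}\sigma\Bigr).
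\end{equation}
Thus $S(\tau)e_p$ is a multiple of $e_{\Phi(p)}$, with
$\Phi(p)=p/(1+\tau u)$. The formula remains valid for complex $u$ with
positive imaginary part.

\begin{definition}
A \emph{wave} is a function $v=\int e_p\,d\mu(p)$, where $\mu$ is a
compactly supported complex measure and the $u$-marginal of $|\mu|$ is
supported in $[-C_0,C_0]$, with density at most $C_0$. Here $C_0$ is a
fixed large constant. Waves are uniformly bounded.
\end{definition}

For $F$ as in theorem~\ref{thm:focus}, let $v(t,x)=TT^*F(t,2Nx)$. Fix
$t\in J$ and substitute $u=1/(t-s)$, $w=uy/2N$ in the explicit kernel of
$U(t-s)$. This shows that $v(t)$ is a wave, and more precisely that
\begin{equation}\label{eq:f}
  v(t)=\int e_p\,f(p)\,dp,\qquad
  \sup_u\int|f(u,w)|\,dw\les1,\qquad |f|\les K^n .
\end{equation}
As in \eqref{eq:energy}, we have $\|v(t)\|_{L^2}^2\les\delta$ for all $t$.

Let $\chi(x)=e^{-|x|^2}$, $\chi_y=\chi(\cdot-y)$ and
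$k(p)=K|\int\chi e_p\,dx|$.

\begin{lemma}\label{lem:kernel}
Let $\mu$ be a positive measure whose $u$-marginal has density $O(1)$.
For all $z\in\R^{1+n}$ and $\lambda\ge1$,
\[
  \int k(z+p)\,d\mu(p)\les1,\qquad
  \int_{|z+p|>\lambda^2\delta}k(z+p)\,d\mu(p)\les\lambda^{-1/2}.
\]
For every wave $v$, every $y\in\R^n$ and every $\varrho>0$,
\begin{equation}\label{eq:ball}
  K\int\chi\Bigl(\frac{x-y}\varrho\Bigr)|v|^2\,dx\les\varrho^{n-2}.
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
  k(u,w)=\pi^{n/2}K(1+K^2u^2)^{-n/4}
  \exp\Bigl(-\frac{K^2|w|^2}{1+K^2u^2}\Bigr).
\]
Since $n\ge3$, integration in $u$ gives the first bound, and the region
$|u|>\lambda\delta/2$ contributes $O(\lambda^{-1/2})$. If
$|u|\le\lambda\delta/2$ and $|w|\ge\lambda^2\delta/2$, the exponential is
at most $e^{-c\lambda^2}$. For \eqref{eq:ball}, expand $|v|^2$ in chirps
and integrate the bound $\varrho^n(1+K\varrho^2|u|)^{-n/2}$.
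\end{proof}

The proof of theorem~\ref{thm:focus} rests on two propositions. The
first is of a familiar type and is proved in appendix~\ref{app}.

\begin{proposition}\label{pro:ball}
Let $v$ be a wave of the form \eqref{eq:f}. If the set $E=\{|v|>1/M\}$ has
measure at least $\delta/M$, then $|E\cap B|\gea\delta$ for some unit
ball $B$.
\end{proposition}

The second is proved in sections~\ref{sec:dual} and~\ref{sec:two}.

\begin{proposition}[Decay between two times]\label{pro:two}
There are $c\in(0,1)$ and $\tau_0>0$ such that, for all waves $v_1,v_2$,
all $y_1,y_2\in\R^n$ and $0\le\tau\le\tau_0$,
\[
  \bigl|\bigl\langle S(\tau)\bigl(\chi_{y_1}|v_1|^2v_1\bigr),\,
  \chi_{y_2}|v_2|^2v_2\bigr\rangle\bigr|\les\delta\,(1+K\tau)^{-c}.
\]
\end{proposition}

\begin{proof}[Proof of theorem~\ref{thm:focus}]
Let $M=2^n/\eps$. Let $t_1<\dots<t_m$ be $\delta$-separated times of the
set in question, lying in an interval of length $\tau_0$. It is enough to
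show that $m\lea1$. Proposition~\ref{pro:ball} provides points $y_j$ with
$\int\chi_{y_j}|v(t_j)|^4\gea\delta$. Put
\[
  g_j=S(-t_j)\bigl(\chi_{y_j}|v(t_j)|^2v(t_j)\bigr).
\]
Then $\langle g_j,v(0)\rangle\gea\delta$, while
$|\langle g_i,g_j\rangle|\les\delta(1+|i-j|)^{-c}$ by
proposition~\ref{pro:two}. Therefore
\[
  m^2\delta^2\lea\|v(0)\|_{L^2}^2\Bigl\|\sum_jg_j\Bigr\|_{L^2}^2
  \les m^{2-c}\delta^2 . \qedhere
\]
\end{proof}

\section{Sums and products of dual numbers}\label{sec:dual}

We make $\R\times\R^n$ a commutative ring by setting
\[
  (a,b)(a',b')=(aa',\,ab'+a'b).
\]
The unit is $(1,0)$, and $(a,b)$ is invertible when $a\ne0$.
Multiplication by $(a,b)$ multiplies Lebesgue measure by $|a|^{n+1}$. The
\emph{fibers} of a set are its sections with fixed first coordinate. A
\emph{tube} of width $h$ and slope $\psi\in\R^n$ is a set of the form
$\{(u,w):|w-w_0-\psi u|\le h\}$.

\begin{lemma}\label{lem:dual}
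Let $\nu$ be a compactly supported probability measure on
$[0,1]\times\R^n$ whose first marginal has density at most $M$. Let
$z=p_1-p_1'$ and $z'=p_2-p_2'$, where the four points are independent
with law $\nu$. Let $H$ be an open set, each fiber of which is covered by
$M$ balls of radius $h$. If $\Prob(zz'\in H)\ge1/M$, then some tube of
width $\lea h$ has $\nu$-measure $\gea1$.
\end{lemma}

We follow the usual scheme of studying the multipliers which almost
preserve a set, and quotients of their differences
\cite{EM,BKT,Bou,He}. The additional points here are the use of
nilpotent multipliers and the stability of Cauchy's functional equation.

Write $Z\prec Y$ if $Z$ is covered by $\lea1$ translates of $Y$. We need
two standard facts about a nonempty bounded open set $D$.
\begin{itemize}
\item \emph{Ruzsa's covering lemma.} If $|D+Z|\lea|D|$, then
  $Z\prec D-D$. (Take a maximal family of disjoint translates of $D$ by
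  elements of $Z$.)
\item \emph{The Balog--Szemer\'edi--Gowers theorem}
  \cite[Theorem~5.4]{TaoP}. If $\|1_D*1_D\|_2^2\gea|D|^3$, there are a
  bounded open set $Y=-Y$ and a point $y$ such that $Y+Y\prec Y$,
  $|Y|\lea|D|$ and $|D\cap(y+Y)|\gea|D|$.
\end{itemize}

\begin{proof}[Proof of lemma~\ref{lem:dual}]
By rescaling the second coordinate we may take $h=1$. We may also assume
that $H$ is bounded and lies above $(-2,2)$. Let
$\bB=\{0\}\times B(0,1)$ and $H'=H+\bB$. Let $\Omega$ be the set of
$z'=(a',b')$ in the support of the law of $z'$ with $|a'|\ge1/(4M^2)$.
Then $\Prob(z'\notin\Omega)\le1/(2M)$.

\emph{Step 1: an approximate group.} Let
\[
  D=\bigl\{z\in(-2,2)\times\R^n:\
  \Prob_{z'}(z'\in\Omega,\ zz'\in H')>1/(4M)\bigr\}.
\]
This set is bounded, and it is open by Fatou's lemma. Since
$z'\bB\subset\bB$, the hypothesis gives
$\Prob(z+\bB\subset D)\ge1/(4M)$. For $z'\in\Omega$ the fibers of
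$(z')^{-1}(H+2\bB)$ have measure $\lea1$. By Fubini's theorem the same is
true of the fibers of $D+\bB$, so $|D+\bB|\lea1$.

Let $g$ be the convolution of $\nu$ with the uniform probability on
$\frac12\bB$. Then $\|g\|_1=1$ and $\|g\|_\infty\les M$. By the
Hausdorff--Young inequality,
\[
  \frac1{4M}\le\langle g*1_D,g\rangle
  \les\|g\|_2\,\|\widehat g\|_4\,\|\widehat{1_D}\|_4
  \lea\|1_D*1_D\|_2^{1/2}.
\]
Hence $1\lea|D|\lea1$, and we obtain $Y$ and $y$ as above. The set
$X=D\cap(y+Y)$ has measure $\gea1$. Since $|X+\bB|\lea|X|$, we have
$\bB\prec X-X\prec Y$. Since the fibers of $X$ have measure $\lea1$, the
projection $\Pi$ of $Y$ on the first axis has measure $\gea1$.

\emph{Step 2: multipliers.} Call $\zeta$ a \emph{multiplier} if
$\zeta Y\prec Y$. The unit is a multiplier, and so are sums, differences
and products of multipliers. We perform only a bounded number of such
operations, so all the constants remain $\lea1$.

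Let $\zeta=(a,b)$ with $1\lea|a|\lea1$. Suppose that $\zeta Y$ meets a
translate of $Y$ in a set $Z$ of measure $\gea1$. Then $|Z+\zeta Y|$ and
$|Z+Y|$ are $\lea|Z|$, so the covering lemma gives $\zeta Y\prec Y$ and
$Y\prec\zeta Y$. Thus $\zeta$ and $\zeta^{-1}$ are multipliers. In
particular, the inverse of a multiplier with $1\lea|a|\lea1$ is a
multiplier.

We also observe that
\begin{equation}\label{eq:nil}
  \text{if $(0,b)$ is a multiplier, then $|b|\lea1$.}
\end{equation}
Indeed, $Y+\bB+(0,b)Y\prec Y$, so this set has measure $\lea1$. Each of
its fibers above $\Pi$ contains a translate of $B(0,1)+\Pi b$, which has
measure $\ges|\Pi||b|$.

\emph{Step 3: many multipliers.} By the definition of $D$,
\[
  \Ex\bigl[1_\Omega(z')\,|z'X\cap H'|\bigr]\gea1 .
\]
Since $|H'|\lea1$, the Cauchy--Schwarz inequality provides
$z''=(a'',b'')\in\Omega$ and a compact set $\mZ\subset\Omega$, with
$\Prob(z'\in\mZ)\gea1$, such that $|z'X\cap z''X|\gea1$ for $z'\in\mZ$. By
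step~2, the elements
\begin{equation}\label{eq:quot}
  \frac{z'}{z''}=\Bigl(\frac{a'}{a''},\frac{b'-\psi a'}{a''}\Bigr),
  \qquad z'\in\mZ,\quad\psi=\frac{b''}{a''},
\end{equation}
are multipliers. Their first coordinates form a set $A$ of measure
$\gea1$ and diameter $\lea1$.

Fix $t\in[0,1]$. By Fubini's theorem there is $s$ such that
$\{a\in A:s+ta\in A\}$ has measure $\gea1$. So there are
$a_1,\dots,a_4\in A$ with $a_1-a_2=t(a_3-a_4)$ and $|a_3-a_4|\gea1$. If
$\zeta_1,\dots,\zeta_4$ are corresponding multipliers, then
\[
  (t,\varphi(t))=\frac{\zeta_1-\zeta_2}{\zeta_3-\zeta_4}
\]
is a multiplier. This defines a function $\varphi$ on all of $[0,1]$. It
is bounded, because $\mZ$ is compact.

\emph{Step 4: conclusion.} By \eqref{eq:nil} there is $\eta\lea1$ such that
\[
  |\varphi(1)|\le\eta,\qquad
  |\varphi(t+t')-\varphi(t)-\varphi(t')|\le\eta
  \quad\text{for }t,t'\ge0,\ t+t'\le1 .
\]
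Let $m=\sup|\varphi|$. For $t\le1/2$ we get $|\varphi(t)|\le(m+\eta)/2$.
For $t>1/2$ we get $|\varphi(t)|\le|\varphi(1-t)|+2\eta$. Hence
$m\le5\eta$.

Applying \eqref{eq:nil} again, every multiplier $(a,b)$ with $|a|\le1$ has
$|b|\lea1$. We use this for \eqref{eq:quot} or for its inverse, and find
that $|b'-\psi a'|\lea1$ on $\mZ$. Finally we fix $p_2'$ so that
$p_2-p_2'\in\mZ$ with probability $\gea1$. This gives the tube.
\end{proof}

\section{Proof of the decay between two times}\label{sec:two}

For $K\tau\les1$, proposition~\ref{pro:two} follows from \eqref{eq:ball}
and unitarity. Assume that $K\tau$ is large, and put
\[
  L=(K\tau)^{1/7},\qquad\ell=L^{-3},\qquad\text{so that}\quad
  \tau\ell^2=L\delta .
\]
Translations and multiplication by $e_{(0,w)}$ map waves to waves. By a
Galilean transformation with velocity $(y_2-y_1)/\tau$, we may therefore
assume that $y_1=y_2=0$. All the values of $u$ which occur below are
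$O(1)$, and we take $\tau_0\le1$ so small that $1/2\le\sigma\le2$ for them.

Write $v_j=\int e_p\,d\mu_j$ and set
\[
  g=S(-\tau)\bigl(\chi|v_2|^2v_2\bigr),\qquad d\rho=K\chi|v_2|^2\,dx .
\]
By \eqref{eq:ball}, $K\|g\|_2^2\les1$ and $\rho(\R^n)\les1$. The function
$\chi$ is an average of the chirps $e_{(0,w)}$, with $w$ Gaussian of width
$\approx\delta$. Hence $g$ is a superposition of chirps with $|u|\les1$
and total mass $O(1)$. For a complex measure $\nu$ let
\[
  f_\nu=\int e_p\,d\nu,\qquad
  \mN(\nu)=\Bigl(K\int\chi|f_\nu|^4|g|^2\,dx\Bigr)^{1/4}.
\]
This is a seminorm, and $\mN(\nu)\les|\nu|(\R^{1+n})$. By the
Cauchy--Schwarz inequality and \eqref{eq:ball}, the inner product in
proposition~\ref{pro:two} is $O(\delta\mN(\mu_1)^2)$.

Call $\nu$ a \emph{piece} if it has compact support in $\mI\times\R^n$,
where $\mI\subset[-2C_0,2C_0]$ is an interval of length $\ell$, and the
$u$-marginal of $|\nu|$ has density at most $C_0/\ell$. The restriction of
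a piece to a Borel set is a piece. The measure $\mu_1$ is $\ell$ times a
sum of $O(1/\ell)$ pieces. So it is enough to prove that
\begin{equation}\label{eq:goal}
  \text{if a piece satisfies $\mN(\nu)\ge1/M$, then $L\lea1$.}
\end{equation}
We suppose that $L\ge C_1M^{C_1}$, with $C_1=C_1(n)$ sufficiently large,
and derive a contradiction. A piece is \emph{heavy} if $\mN(\nu)\gea1$. We
shall pass a bounded number of times to heavy restrictions, by means of
the next lemma.

\begin{lemma}\label{lem:refine}
Let $\mN(\nu)\ge2\eta$, let $m>0$, and let $\mathcal S$ be a family of Borel
sets. Suppose that for every restriction $\nu'$ of $\nu$ with
$\mN(\nu')\ge\eta$ there is $S\in\mathcal S$ with $|\nu'|(S)\ge m$. Then
the restriction $\nu''$ of the piece $\nu$ to some subset of a member of
$\mathcal S$ satisfies $\mN(\nu'')\ges m\eta$.
\end{lemma}

\begin{proof}
Remove such sets one after another until the remainder has $\mN<\eta$.
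This takes $O(1/m)$ steps. Now use the triangle inequality.
\end{proof}

\begin{lemma}\label{lem:test}
\begin{enumerate}
\item Every heavy piece has a heavy restriction supported in
  $\mI\times B$, where $B$ is a ball of radius $1/\tau$.
\item Let $\nu$ be a heavy piece supported in $\mI\times B$, where $B$ has
  radius $\varrho\le1/\tau$. Fix $p_*\in\mI\times B$. There is $p_0$ such
  that $\bar p=p_0+2p_*=(\bar u,\bar w)$ satisfies $|\bar u|\les1$ and
  $|\tau\bar w|\lea1$, and
  \begin{equation}\label{eq:V}
    \int|\mV|\,d\rho\gea1,\qquad
    \mV(x)=\iint e^{i\phi(p_0+p_1+p_2,x)}\,d\nu(p_1)\,d\nu(p_2).
  \end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
  \mN(\nu)^4=K\bigl\langle S(\tau)\bigl(\chi f_\nu^2\,\overline{f_\nu}^2g\bigr),\,
  \chi|v_2|^2v_2\bigr\rangle .
\]
Expanding $\overline{f_\nu}^2g$ in chirps, we get
\begin{equation}\label{eq:sup}
  \mN(\nu)^4\les\sup_{p_0:\,|u_0|\les1}
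  \int\bigl|S(\tau)(\chi f_\nu^2e_{p_0})\bigr|\,d\rho .
\end{equation}
Since $\chi e_p=e_{(u+i\delta,w)}$, formula \eqref{eq:phi} gives
$|S(\tau)(\chi e_p)|\les e^{-c|x+\tau w|^2}$. Using \eqref{eq:ball} for the
weight $\chi^{1/2}$, we bound the integral in \eqref{eq:sup} by a constant
times
\begin{equation}\label{eq:gauss}
  \iint e^{-c|\tau(w_0+w_1+w_2)|^2}\,d|\nu|(p_1)\,d|\nu|(p_2).
\end{equation}
This is $\les\sup_B|\nu|(\mI\times B)$, the supremum being over balls of
radius $1/\tau$. Lemma~\ref{lem:refine} now gives (1).

For (2), choose $p_0$ so that the integral in \eqref{eq:sup} is $\gea1$.
Then \eqref{eq:gauss} forces $|\tau\bar w|\lea1$. Write $\chi$ as an
average of the chirps $e_{(0,w)}$ and discard the Gaussian tail. After a
shift of $w_0$ of size $\lea1$, we find that
$\int|S(\tau)(f_\nu^2e_{p_0})|\,d\rho\gea1$. The factor $\sigma^{-n/2}$ is
constant on the domain of integration up to an error $O(\ell)$, which is
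negligible. This proves \eqref{eq:V}.
\end{proof}

\begin{lemma}\label{lem:product}
Let $\nu$ be as in lemma~\ref{lem:test}(2), and put
$\theta=1+L\tau\varrho$. Let $p_1,p_1',p_2,p_2'$ be independent, with law
proportional to $|\nu|$, and let $z=(p_1-p_1')/\ell$,
$z'=(p_2-p_2')/\ell$. There is an open set $H$ with
$\Prob(zz'\in H)\gea1$ whose part above any interval of length $1/L$ is
covered by $\lea1$ balls of radius $\theta/L$.
\end{lemma}

\begin{proof}
Define the second difference
\begin{align*}
  \Xi={}&\Phi(p_0+p_1+p_2)-\Phi(p_0+p_1'+p_2)\\
  &-\Phi(p_0+p_1+p_2')+\Phi(p_0+p_1'+p_2').
\end{align*}
Two applications of the Cauchy--Schwarz inequality remove the phases of
$\nu$ and give $|\mV(x)|^4\les\Ex[\omega\,e_\Xi(x)]$, where $\omega$ is
unimodular and independent of $x$. We integrate against $\rho$ and expand
$|v_2|^2$ in chirps. By \eqref{eq:V} and H\"older's inequality,
\[
  \Ex\,P(\Xi)\gea1,\qquad P(\zeta)=\int k(\zeta+p)\,d\mu(p),
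\]
where $\mu$ is the convolution of $|\mu_2|$ with its reflection. By
lemma~\ref{lem:kernel}, $P\les1$. So there is $M_1\lea1$ such that $\Xi$
lies in $H_0=\{P\ge1/M_1\}$ with probability $\gea1$.

Let $\lambda=CM_1^2$. Lemma~\ref{lem:kernel} and the bound $k\les K$ show
that
\[
  \mu\bigl(B(-\zeta,\lambda^2\delta)\bigr)\ges\delta/M_1
  \qquad\text{for }\zeta\in H_0 .
\]
For points $\zeta$ above one interval of length $\delta$, these balls lie
in a strip of $\mu$-measure $O(\lambda^2\delta)$. At most $\lea1$ of them
can be disjoint. Hence the part of $H_0$ above any interval of length
$\delta$ is covered by $\lea1$ balls of radius $\delta$.

Next we compute
\[
  D^2\Phi(u,w)\bigl[(a,b),(a',b')\bigr]
  =-\frac\tau{\sigma^2}\Bigl(\frac{2aa'}\sigma,\
  ab'+a'b-\frac{2aa'}\sigma\,\tau w\Bigr).
\]
The quantity $\Xi$ is an average of $D^2\Phi[\ell z,\ell z']$ over points
of $p_0+2(\mI\times B)$. On this set $\sigma$ varies by $O(\tau\ell)$ and
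$w$ by $O(\varrho)$, and $|\tau w|\lea1$. We replace these points by
$\bar p$. The error in the first component is
\[
  O(\tau^2\ell^3)=O(\delta L^{-2}).
\]
The error in the second is
\[
  O(\tau^2\ell^2\varrho+M^C\tau^2\ell^3)=O(\theta\delta).
\]
Thus, with $\bar\sigma=1+\tau\bar u$,
\[
  \Xi=L\delta\,\mathcal L(zz')+\bigl(O(\delta),O(\theta\delta)\bigr),\qquad
  \mathcal L(a,b)=-\frac1{\bar\sigma^2}\Bigl(\frac{2a}{\bar\sigma},\
  b-\frac{2a}{\bar\sigma}\,\tau\bar w\Bigr).
\]
The map $\mathcal L^{-1}$ has norm $\lea1$ and multiplies the first
coordinate by a constant of modulus $\approx1$. We take for $H$ the image
under $(L\delta\mathcal L)^{-1}$ of the sum of $H_0$ and an open box
containing the errors.
\end{proof}

\begin{lemma}\label{lem:tube}
A piece as in lemma~\ref{lem:test}(2) has a heavy restriction supported
in a tube of width $\lea\ell\theta/L$ and slope $|\psi|\lea\theta$, where
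$\theta=1+L\tau\varrho$.
\end{lemma}

\begin{proof}
A heavy piece has total mass $\gea1$. After normalization and dilation by
$1/\ell$, its $u$-marginal therefore has density $\lea1$. By
lemmas~\ref{lem:product} and~\ref{lem:dual}, every heavy restriction of
$\nu$ gives mass $\gea1$ to a tube of width $\lea\ell\theta/L$. By
lemma~\ref{lem:refine}, some heavy restriction is supported in such a
tube. Let $\psi$ be its slope.

Apply lemma~\ref{lem:product} to this restriction. If $a,a'$ are the first
coordinates of $z,z'$, then $zz'=(aa',2\psi aa'+e)$ with
$|e|\lea\theta/L$. So the event $zz'\in H$ confines $aa'$ to a set
$A\subset[-1,1]$ which has measure $\lea\theta/(L|\psi|)$ in each interval
of length $1/L$. Hence $|A|\lea\theta/|\psi|$. The variables $a,a'$ are
independent with densities $\lea1$, so the density of $aa'$ at $t$ is
$\lea\log(2/|t|)$. It follows that
$1\lea\Prob(aa'\in A)\lea|A|^{1/2}$, and $|\psi|\lea\theta$.
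\end{proof}

\begin{proof}[Proof of \eqref{eq:goal}]
By lemma~\ref{lem:test}(1) we may start with $\varrho=1/\tau$, for which
$\theta\le2L$. Lemma~\ref{lem:tube} gives a heavy piece whose
$w$-support has diameter $\lea\ell L=L^{-2}$. We can then apply
lemma~\ref{lem:tube} again with $\varrho=1/L$, for which $\theta\le2$. We
arrive at a heavy piece $\nu$ supported on points
\[
  p=p_*+\ell\,(a,\ \psi a+e/L),\qquad|a|\le1,\quad|e|\lea1,\quad|\psi|\lea1,
\]
where $p_*$ is a fixed point of the support. Apply
lemma~\ref{lem:test}(2) to it.

By \eqref{eq:ball} we have $\rho(\{|x|>\lambda\})\les e^{-\lambda^2/2}$, so
we may restrict the integral in \eqref{eq:V} to a region $|x|\lea1$. There,
by \eqref{eq:phi}, the third derivatives of $\phi$ in $p$ are
$\lea K\tau^2$ near $\bar p$. Taylor's formula shows that
$\phi(p_0+p_1+p_2,x)$ is the sum of a function of $(p_1,x)$, a function of
$(p_2,x)$, an error $\lea K\tau^2\ell^3\le L^{-2}$, and the bilinear term
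\[
  D^2\phi(\bar p,x)[p_1-p_*,\,p_2-p_*]
  =-\frac2{\bar\sigma}\Bigl(L|\xi|^2a_1a_2
  +\xi\cdot(a_1e_2+a_2e_1)+\frac{e_1\cdot e_2}L\Bigr).
\]
Here $\xi=\psi-(x+\tau\bar w)/\bar\sigma$, so that $|\xi|\lea1$.

The last two terms contribute to $e^{i\phi}$ a smooth function of
$(a_1,e_1,a_2,e_2)$ on a box of side $\lea1$, whose derivatives up to any
fixed order are $\lea1$. We expand it in a Fourier series on a larger box.
The sum of the moduli of the coefficients is $\lea1$, and each term
separates $p_1$ from $p_2$. The $a$-marginal of $|\nu|$ has density $O(1)$,
so we are left with integrals
\[
  \iint e^{-2iL|\xi|^2a_1a_2/\bar\sigma}\,b_1(a_1)\,b_2(a_2)\,da_1\,da_2,
\]
where $b_1,b_2$ are bounded and supported in $[-1,1]$. By Plancherel's
theorem these are $O(L^{-1/2}|\xi|^{-1})$. Hence $|\mV(x)|\lea L^{-1/4}$
wherever $|\xi|\ge L^{-1/4}$. The remaining points $x$ form a ball of
radius $O(L^{-1/4})$, whose $\rho$-measure is $O(L^{-1/4})$ by
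\eqref{eq:ball}. So \eqref{eq:V} gives $1\lea L^{-1/4}$, which is the
desired contradiction.
\end{proof}

This completes the proof of proposition~\ref{pro:two}.

\section{Necessary conditions}

We give three examples. The \emph{repeated focusing} example excludes
$\gamma\ge2/q$ and finishes the proof of theorem~\ref{thm:global}. The
\emph{train track} example limits the size of $c_n$. The \emph{null cone}
example shows that ellipticity is needed. Below, $c$ is a small positive
constant.

\begin{example}[Repeated focusing]\label{ex:focus}
We superpose copies of the focusing example of \cite{F} at many scales.
Assume \eqref{eq:scaling}, $r>2$ and $\gamma\ge2/q$. For $\lambda=4^j$,
$1\le j\le m$, let $F_j(s,y)=e^{-i\lambda^2/4|s|}$ on
$\{-2\lambda\le s\le-\lambda,\ |y|\le c\}$ and zero elsewhere. Let $G_j$ be
the characteristic function of $\{0\le t\le c,\ ||x|-\lambda|\le c\}$. On
these sets
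\[
  \frac{|x-y|^2}{4(t-s)}=\frac{\lambda^2}{4|s|}+O(c).
\]
So $\langle(TT^*)_RF_j,G_j\rangle$ has modulus $\approx\lambda^{n/2}$ and
an almost constant argument. The norms of $F_j$ and $G_j$ are
$\approx\lambda^{1/\qt'}$ and $\approx\lambda^{(n-1)/r'}$. By
\eqref{eq:scaling2}, the pairing of the normalized functions is
$\approx\lambda^{\gamma/2-1/q}\ge1$.

Let $F$ and $G$ be the sums of the normalized functions, taken with the
same random signs. The expected pairing has modulus $\ges m$. The $F_j$
are disjoint in time and the $G_j$ are disjoint in space, so
\eqref{eq:global} implies $m\les m^{1/\qt'+1/r'}$. This forces
$1/\qt+1/r\le1$. But \eqref{eq:scaling2} gives
\[
  \frac1\qt+\frac1r=1+(n-2)\Bigl(\frac12-\frac1r\Bigr)
  +\frac\gamma2-\frac1q>1 .
\]
\end{example}

\begin{example}[Train tracks]\label{ex:track}
We show that \eqref{eq:local}, with $J=[2,3]$, and hence also
\eqref{eq:global}, requires
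\begin{equation}\label{eq:track}
  \gamma\le\frac23\Bigl(\frac12-\frac1r+\frac1q\Bigr).
\end{equation}
This is stronger than $\gamma\le2/q$ when $1/q>\frac12(\frac12-\frac1r)$.
The sets we use are modeled on the train tracks of Katz and
Tao~\cite{KaT}.

Let $h=K^{-1/3}$ and let $\mathbf e_1,\mathbf e_2$ be the first two
coordinate vectors. For integers $j$ with $1/2\le jh\le3/4$, let $P_j$
consist of the points
\[
  \bigl(jh+mh^2+a,\ (2mh^2+a)\mathbf e_1+b\bigr),
\]
where $m\in\Z\cap[0,c/h]$, $0\le a\le ch^2$ and $|b|\le c\delta$. Choose $F$
so that \eqref{eq:f} holds at $t=2$ with $f=K^n\sum_j\pm1_{P_j}$. Its norm
is $O(N^{n/\rt})$.

Let $0\le\tau\le ch$ and $\sigma_j=1+\tau jh$. For $|x|\les1$ and
$p\in P_j$, \eqref{eq:phi} gives
\[
  \phi(p,x)=\phi((jh,0),x)
  +\frac mh\Bigl(\frac{|x|^2}{\sigma_j^2}-\frac{4x_1}{\sigma_j}\Bigr)
  +\frac a{h^3}\Bigl(\frac{|x|^2}{\sigma_j^2}-\frac{2x_1}{\sigma_j}\Bigr)+O(c).
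\]
Let $E$ be the set of $x$ near $\mathbf e_1+\mathbf e_2$ such that
\[
  \bigl||x|^2-2x_1\bigr|\le h,\qquad
  \dist\bigl(|x|^2-4x_1,\,2\pi h\Z\bigr)\le h^2 .
\]
Then $|E|\approx h^2$. On $E$ the second bracket is $O(h)$, and the first
equals
\[
  |x|^2-4x_1-2(\sigma_j-1)(|x|^2-2x_1)+O(h^2)\in2\pi h\Z+O(h^2).
\]
So $\phi$ is constant on $P_j$ modulo $2\pi$, up to $O(c)$. Each $P_j$
therefore contributes a term of modulus $\approx h$ to $v(2+\tau,x)$. By
Khintchine's inequality, for some choice of signs the average of $|v|$
over $[2,2+ch]\times E$ is $\ges h^{1/2}$. In the original variables,
\eqref{eq:local} then gives
\[
  h^{1/2+1/q}(N^nh^2)^{1/r}\les N^{n/\rt}.
\]
Since $h=N^{-2/3}$, letting $N\to\infty$ proves \eqref{eq:track}.
\end{example}

\begin{example}[Null cone]\label{ex:cone}
Let $Q(x)=\sum\pm x_j^2$, with both signs present. The non-elliptic group
with kernel $C|t|^{-n/2}e^{iQ(x-y)/4t}$ satisfies the energy and dispersive
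estimates, so the abstract theorem of \cite{F} gives it the estimates of
theorem~\ref{thm:FV}. Let $F$ be the characteristic function of
$[0,1]\times\{|y|\le c/N\}$. The set $\{|x|\le N,\ |Q(x)|\le c\}$ has
measure $\approx N^{n-2}$. On it the phase is $O(c)$ for all
$t\in[2,3]$, so the solution has size $N^{-n}$ there. Thus
\eqref{eq:global} requires $N^{-n+(n-2)/r}\les N^{-n/\rt'}$, that is,
$\gamma\le0$. By duality it also requires $\gt\le0$.

The proof in \cite{F} that acceptability is necessary does not depend on
the signs in $Q$. So, in the non sharp case, Foschi's range is exactly the
range for this group. Jeong, Kwon and Lee~\cite{JKL} found a similar
difference between elliptic and non-elliptic operators for uniform
Sobolev inequalities.
\end{example}

\section{Open questions}

\begin{remark}
Does theorem~\ref{thm:global} hold with $c_n=1/2$? That is the largest
value allowed by \eqref{eq:track}. Our argument cannot reach it, since it
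loses powers of $M$ at each step.
\end{remark}

\begin{remark}
Is \eqref{eq:track} sharp on an open set of exponents? An answer seems to
require a form of theorem~\ref{thm:focus} with the optimal dependence on
$\eps$.
\end{remark}

\appendix

\section{Details on proposition~\ref{pro:ball}}\label{app}

The argument combines the summation in time of \cite{KT} with the
bilinear method of \cite{TVV}, as it is used for refined Strichartz
inequalities \cite{BV}. Let
\[
  \mE\varphi(u,w)=\int e^{-i(u|x|^2-2w\cdot x)}\varphi(x)\,dx .
\]
We use Tao's bilinear theorem~\cite{TaoB} in its rescaled form. If
$s>(n+3)/(n+1)$, and $\varphi,\varphi'$ are supported in cubes of side $d$
at distance $\approx d$, then
\begin{equation}\label{eq:bilinear}
  \|\mE\varphi\,\mE\varphi'\|_{L^s(\R^{1+n})}
  \les d^{\,n-(n+2)/s}\|\varphi\|_2\|\varphi'\|_2 .
\end{equation}
Fix such an $s$ with $\alpha=(n+2)/s-n>0$.

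We may replace $E$ by a bounded subset of at least half its measure.
Cutting the $u$-axis into intervals of length $\delta$, we write
\[
  v=\delta\sum_{|j|\les K}e^{ij|x|^2}v_j,\qquad
  v_j(x)=\int_0^1\!\!\int e^{i(u|x|^2-2w\cdot x)}f_j(u,w)\,dw\,du,
\]
where $f_j(u,w)=\delta^nf((j+u)\delta,\delta w)$. By \eqref{eq:f},
$f_j(u,\cdot)$ is bounded in $L^1\cap L^\infty$, so $v_j$ is bounded in
$L^2\cap L^\infty$.

Let $0<\eta<1$. Take a smooth nonnegative partition of unity
$\sum_{k\in\Z^n}\vartheta(x-k)=1$ subordinate to the cubes
$Q_k=k+[-1,1]^n$. Call $Q_k$ \emph{rich for $j$} if
$\|v_j\|_{L^2(Q_k)}>\eta$. For each $j$ there are $O(\eta^{-2})$ rich
cubes. Let $m_j$ be the sum of the $\vartheta(\cdot-k)$ over the cubes
which meet $E$ and are not rich for $j$. We claim that, for some $c>0$,
\begin{equation}\label{eq:poor}
  \|m_jv_j\|_2^2\les\eta^c .
\end{equation}

Put $\varphi=m_j^2v_j$. Then $\|\varphi\|_2\les1$, and the $L^2$ norm of
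$\varphi$ on any unit cube is $O(\eta)$. Moreover
\[
  \|m_jv_j\|_2^4=\Bigl|\int f_j\,\overline{\mE\varphi}\Bigr|^2
  \les\int|f_j|\,|\mE\varphi|^2 .
\]
Let $d_0\ge1$ be dyadic and let $\varphi_Q=\varphi1_Q$. We write
$(\mE\varphi)^2$ as the sum of $\mE\varphi_Q\,\mE\varphi_{Q'}$ over two kinds
of pairs of dyadic cubes of equal side.
\begin{itemize}
\item Nonadjacent cubes of side $d\ge d_0$ with adjacent parents. By
  \eqref{eq:bilinear} and H\"older's inequality, these contribute
  $O(\sum_{d\ge d_0}d^{-\alpha})=O(d_0^{-\alpha})$.
\item Equal or adjacent cubes of side $d_0$. For fixed $u$, the products
  have boundedly overlapping Fourier supports. The $L^2_w$ norm of their
  sum is therefore
  \[
    \les\Bigl(\sum\|\varphi_Q\|_1^2\|\varphi_{Q'}\|_2^2\Bigr)^{1/2}
    \les d_0^n\eta,
  \]
  and they contribute $O(d_0^n\eta)$.
\end{itemize}
Optimizing $d_0$ proves \eqref{eq:poor}.

The functions $m_jm_{j'}$ have compact support and uniformly bounded
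derivatives. By stationary phase,
\[
  \Bigl|\int m_jm_{j'}\,e^{i(a|x|^2-2b\cdot x)}\,dx\Bigr|\les|a|^{-n/2}
  \qquad\text{for }|a|\ge1,\ b\in\R^n .
\]
So the inner product of $e^{ij|x|^2}m_jv_j$ and $e^{ij'|x|^2}m_{j'}v_{j'}$
is $O(|j-j'|^{-n/2})$ when $|j-j'|\ge2$. It is always $O(\eta^c)$, by
\eqref{eq:poor}. Since $n\ge3$, we get
\[
  \Bigl\|\delta\sum_je^{ij|x|^2}m_jv_j\Bigr\|_2^2\les\delta\,\eta^{c/3}.
\]
By Chebyshev's inequality we can choose $\eta\gea1$ so that this sum has
modulus at most $1/(2M)$ on half of $E$. At each such point,
\[
  \delta\sum_j(1-m_j)|v_j|\ge\frac1{2M}.
\]
The point therefore lies in a cube which is rich for $\ges K/M$ values of
$j$. There are only $O(M\eta^{-2})$ such cubes, so one of them contains a
part of $E$ of measure $\gea\delta$. Covering that cube by $O(1)$ unit
balls proves proposition~\ref{pro:ball}.

\end{document}
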